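# Sharp exponents in Krylov's estimate and in the $W^{2,\varepsilon}$ estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the parabolic counterpart of Pucci's problem. For measurable coefficients with ellipticity ratio $K\ge (n-1)^2$, Krylov's $L^p$ maximum principle holds exactly when $p>\max\{\frac{n+2}2,\,1+n\frac{\sqrt K-1}{\sqrt K+1}\}$. We find the sharp exponent for all $K$ when $n\le4$, and for all $n$ and $K$ when the upper ellipticity bound is imposed on the trace. We also determine the optimal exponent in the elliptic $W^{2,\varepsilon}$ estimate, for every dimension and every ellipticity ratio.

## 1. Introduction

Maz'ya and McOwen [MM] showed that, once Dini continuity fails, singular solutions of a nondivergence equation can differ from the constant-coefficient fundamental solution by an unbounded factor. For merely measurable coefficients the factor can be a power. The basic question is then which integrability exponents the ellipticity alone guarantees.

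For $K>1$ consider the classes of symmetric $n\times n$ matrices
$$\mathcal A_K=\{I\le A\le KI\},\qquad \mathcal T_K=\{A\ge I,\ \operatorname{tr}A\le K+n-1\}\subset\mathcal A_K,$$
and put $\mathcal M^-(X)=\min_{\mathcal A_K}A:X=\operatorname{tr}X^+-K\operatorname{tr}X^-$.

### Krylov's estimate

Let $L=\partial_t+A(t,x):D^2$, where $A$ is Borel with values in a class $\mathcal A$. Reversing time gives the forward operator. Let $U=(0,1)\times B_1$, and let $\partial'U$ be the union of its lateral boundary and its top. Krylov's estimate is
$$\sup_Uu\le\sup_{\partial'U}u+C\|(Lu)^-\|_{L^p(U)},\qquad u\in W^{1,2}_{p,\rm loc}(U)\cap C(\overline U).\tag{1}$$
It is dual to an $L^{p/(p-1)}$ bound for the fundamental solution.

Away from its pole, the fundamental solution is an *adjoint solution*: a measure $W\ge0$ with $\int L\varphi\,dW=0$ for all test functions $\varphi$. With $C_r=(-r^2,r^2)\times B_r$, the corresponding estimate for adjoint solutions in $C_2$ is
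$$\|W\|_{L^q(C_1)}\le C\,W(C_2).\tag{2}$$
In (1) and (2), $C$ may depend only on $\mathcal A$ and the exponent.

Krylov [K] proved (1) for $p=n+1$; see also Tso [T]. The results of Fabes–Stroock [FS], Cabré [C] and Escauriaza [E] lower the exponent by an unspecified amount. The case $n=1$ was recently studied by Dong and Li [DL].

The elliptic analogue is Pucci's problem of 1966. After [AIM] and [KT], it was solved in 2026 by Chen–Trudinger–Wang [CTW] and, for fixed trace, by Hung–Wu [HW]. To my knowledge the sharp parabolic exponent was not known for any $n\ge2$.

Define
$$p_*(n,K)=\begin{cases}\dfrac{nK}{K+n-1},&K\le(n-1)^2,\\[3mm] 1+n\,\dfrac{\sqrt K-1}{\sqrt K+1},&K\ge(n-1)^2.\end{cases}$$

**Theorem 1.** *Let $n\ge1$ and $K>1$. Let $\mathcal A=\mathcal A_K$ with $K\ge(n-1)^2$, or $\mathcal A=\mathcal T_K$ with $K$ arbitrary.*

*(a) Estimate (1) holds if and only if $p>\max\{p_*,\frac{n+2}2\}$.*

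*(b) Estimate (2) holds if and only if $q<p_*/(p_*-1)$.*

*If $n\le4$, then (a) holds for $\mathcal A_K$ for every $K>1$.*

The first branch of $p_*$ is Pucci's elliptic exponent. Beyond $K=(n-1)^2$, oscillation in time makes the exponent strictly larger. For $\mathcal A_K$ with $K<(n-1)^2$, I do not determine the exponent in (b), nor in (a) when $n\ge5$.

### The $W^{2,\varepsilon}$ estimate

Let $u\in C(\overline B_1)$ satisfy $|u|\le1$ and $\mathcal M^-(D^2u)\le0$ in the viscosity sense. Let $\Theta_u(x)$ be the least $s\ge0$ such that a paraboloid with Hessian $-sI$ lies below $u$ in $B_1$ and touches it at $x$. The $W^{2,\varepsilon}$ estimate, which goes back to Lin [L], is
$$|\{x\in B_{1/2}:\Theta_u(x)>s\}|\le Cs^{-\varepsilon}.\tag{3}$$

Armstrong, Silvestre and Smart [ASS] showed that $\varepsilon$ bounds from below the codimension of the singular set for $C^1$ fully nonlinear equations, and they raised the question of its optimal value. Mooney [M] proved a lower bound polynomial in $1/K$. Radial examples give $\varepsilon\le n/(1+(n-1)K)$ [ASS, NT1]. Nascimento and Teixeira [NT2] recently found the optimal value for $n=2$, and in one regime for $n=3$.

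For $1\le j\le n-1$ put $y_j=K(n-j)/j$. Let $\varepsilon_j\in(0,1)$ be the unique root of
$$\int_0^\infty\Big[1-(1-\tau)_+^{\,n-j}(1+y_j\tau)^j\Big]\tau^{-1-\varepsilon}\,d\tau=0.\tag{4}$$

**Theorem 2.** *Let $n\ge2$ and $K>1$. Estimate (3) holds with a constant independent of $u$ if and only if $\varepsilon\le\varepsilon_*:=\min_j\varepsilon_j$.*

Here $\varepsilon_1$ is the radial value. For example, when $n=3$,
$$\varepsilon_*=\frac3{2K+1}\quad(K\le4),\qquad \varepsilon_*=\frac{K+10-\sqrt{K^2+20K+4}}{2K+4}\quad(K\ge4).$$

### Method

Morse theory was introduced into Hessian integral inequalities by Šverák [S]. From [CTW] I take the function $Q$ of Section 4, its combination with an obstacle problem, and the form of the counterexamples, which are staircase laminates in the sense of Faraco [F]. The counting of separating saddles follows Guerra [G]. The positive half of Theorem 2 uses the contact-set method, as do [M, NT2].

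Two further ingredients drive Theorem 1. The first is a set of Morse inequalities for $\operatorname{diag}(w_t,D^2w)$, which is not a Hessian. The second is an anisotropic integrand for exponents $p>n$, where the extremal configurations treat time and space differently.

## 2. Parabolic Morse inequalities

Put $N=n+1$, $z=(t,x)$, $\mathbb T=\mathbb R^N/\mathbb Z^N$ and
$$Zw=\operatorname{diag}(w_t,D^2w).$$
The index $\operatorname{ind}Z$ is the number of negative eigenvalues. The functions
$$M_\ell(Z)=(-1)^\ell\det Z\;1_{\{\operatorname{ind}Z\le\ell\}}$$
are continuous. For $\Lambda=\operatorname{diag}(\beta_0,\dots,\beta_n)$ let $w_\Lambda=\beta_0t+\frac12\sum_{i\ge1}\beta_ix_i^2$. We say that $w$ has *mean* $\Lambda$ if $w-w_\Lambda$ is $\mathbb Z^N$-periodic. Integrals of periodic functions are taken over $\mathbb T$.

Fix a smooth $w$ of mean $\Lambda$ and a number $\alpha>0$. Define
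$$f_{h,\xi}=e^{t/\alpha}(w-\xi\cdot x-h),\qquad \Psi=(w-x\cdot Dw+\alpha w_t,\ Dw),$$
$$Z_\alpha w=\begin{pmatrix}w_t+\alpha w_{tt}&\sqrt\alpha\,Dw_t^{T}\\ \sqrt\alpha\,Dw_t&D^2w\end{pmatrix}.$$
Direct differentiation gives three facts:

- A point $z$ is critical for $f_{h,\xi}$ exactly when $\Psi(z)=(h,\xi)$.
- At such a point, the full Hessian of $f_{h,\xi}$ is congruent to $Z_\alpha w(z)$.
- The Jacobian of $\Psi$ is $\det Z_\alpha w$.

Put $F^w_z=f_{\Psi(z)}-f_{\Psi(z)}(z)$. This function depends linearly on $w$.

Call $z$ a *saddle* if $Z_\alpha w(z)$ is nonsingular of index one. Let $e$ be a negative direction for the Hessian of $F_z^w$ at $z$. The saddle is *nonseparating* if the points $z\pm\theta e$ lie in the same component of $\{F_z^w<0\}$ for small $\theta>0$. This does not depend on $e$. A connecting path persists under perturbation, so the nonseparating saddles form an open set. Hence
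$$E(w)=\{\operatorname{ind}Z_\alpha w\le1\}\setminus\{\text{nonseparating saddles}\}$$
is a periodic Borel set.

**Lemma 3.** *Let $\Lambda$ be nonsingular.*

*(i) $\int M_\ell(Z_\alpha w)\ge M_\ell(\Lambda)$, with equality for $\ell=N$.*

*(ii) The integral $\int_{E(w)}\det Z_\alpha w$ equals $\det\Lambda$ if $\Lambda>0$, and is $\le0$ otherwise.*

*Proof.* Write $\Lambda=\operatorname{diag}(\beta_0,\Lambda')$. Translating $z$ by $(a_0,a)\in\mathbb Z^N$ changes $\Psi(z)=(h,\xi)$ into
$$\big(h+\beta_0a_0-a\cdot\xi-\tfrac12a\cdot\Lambda'a,\ \ \xi+\Lambda'a\big).$$
This action is free and has fundamental domain $\mathcal D=\Lambda[0,1)^N$. So $\Psi^{-1}(\mathcal D)$ is a fundamental domain for $\mathbb T$. For every periodic Borel set $S$, the area formula gives
$$\int_S|\det Z_\alpha w|=\int_{\mathcal D}\#\big(S\cap\Psi^{-1}(h,\xi)\big)\,dh\,d\xi,\qquad|\mathcal D|=|\det\Lambda|.\tag{5}$$

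The map $\Psi$ is proper. By Sard's theorem, for almost every $(h,\xi)$ the function $f=f_{h,\xi}$ has finitely many critical points, all nondegenerate. The critical value at $(t,x)$ has gradient $-e^{t/\alpha}(1,x)$ with respect to $(h,\xi)$. These gradients are distinct, so the critical values are distinct for almost every $(h,\xi)$. Fix such a parameter, and let $n_j$ be the number of critical points of index $j$.

For large $R$, the box $\mathcal B=\{|t|\le R^3,\ |x_i|\le R\}$ contains all critical points and a connecting path for each nonseparating saddle of $f$. On this box,
$$\partial_{x_i}f=e^{t/\alpha}(\beta_ix_i+O(1)),\qquad \partial_tf=\alpha^{-1}e^{t/\alpha}(\beta_0t+O(R^2)).$$
So the negative gradient flow leaves $\mathcal B$ transversally through the union $\mathcal B^-$ of the faces with $\beta_i<0$, and enters through the other faces. The pair $(\mathcal B,\mathcal B^-)$ has the homology of a single cell of dimension $\nu=\operatorname{ind}\Lambda$.

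By Morse theory in an isolating block (see [CZ]), the set $Y_a=\mathcal B^-\cup(\mathcal B\cap\{f\le a\})$ changes, up to homotopy, by the attachment of one $j$-cell at each critical point of index $j$. The Morse inequalities read
$$\sum_{j\le\ell}(-1)^{\ell-j}n_j\ge(-1)^{\ell-\nu}1_{\{\nu\le\ell\}},$$
with equality for $\ell=N$. With (5), this proves (i).

For (ii), count the components of $Y_a$ as $a$ increases. Each minimum creates one. The number drops, by one, only at a separating saddle.

If $\nu=0$, then $\mathcal B^-$ is empty, every separating saddle causes a drop, and the count goes from $0$ to $1$. If $\nu\ge1$, the count starts at a value $\ge1$ and ends at $1$. Thus $n_0-\#\{\text{separating saddles}\}$ equals $1$ in the first case and is $\le0$ in the second. Apply (5). ∎

Letting $\alpha\to0$ and then using mollification, we obtain (i) with $Zw$ in place of $Z_\alpha w$ whenever $w_t$ and $D^2w$ are bounded.

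The next two sections prove the following key inequality. Put $m(X)=\min_{A\in\mathcal A}A:X$.

**Proposition 4.** *Let $\mathcal A$ be as in Theorem 1, and suppose that $p=p_*(n,K)$ is not an integer. There are $c,c_0>0$ such that every smooth $w$ of mean $I$ satisfies*
$$\int_{\{cw_t+m(D^2w)\ge0\}}|Zw|^p\ge c_0.$$

Throughout the proof, $\delta=N-p$. If $K\ge(n-1)^2$, then
$$K\delta^2=(2n-\delta)^2.\tag{6}$$

## 3. Proof of Proposition 4 when $p>n$

Here $0<\delta<1$. Put $r=2-\delta$ and $c=nr/\delta$. For $1\le i\le n$, let $V_i=t+x_i^2/2$ and $T_i=Z_\alpha V_i$. Thus $T_i$ is the projection onto the $(t,x_i)$-plane. On the closed cone $\{\operatorname{ind}Z\le1\}$ define
$$\Phi(Z)=\sum_{i=1}^n\int_0^\infty\big[\det Z+M_1(Z-\tau T_i)\big]\tau^{-1-\delta}\,d\tau.$$

Let $\tau_0\le|Z|$ be the last $\tau$ with $\operatorname{ind}(Z-\tau T_i)\le1$. The bracket equals $\det Z-\det(Z-\min(\tau,\tau_0)T_i)$, so it is $O(|Z|^{n}\min(\tau,|Z|))$. Hence $\Phi$ is continuous and homogeneous of degree $p$.

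**Step 1: an integral inequality.** Let $w_\tau=w-\tau V_i$. Since
$$e^{t/\alpha}(t-t_0-\alpha)\ge-\alpha e^{t_0/\alpha},$$
we have $F_z^{V_i}\ge0$ for every $z=(t_0,x_0)$. Therefore $\{F^w_z<0\}\subset\{F_z^{w_\tau}<0\}$. Also $Z_\alpha w_\tau\le Z_\alpha w$.

It follows that if a nonseparating saddle of $w$ is a saddle of $w_\tau$, then it is nonseparating for $w_\tau$. So every point of $E(w_\tau)$ at which $Z_\alpha w_\tau$ is nonsingular belongs to $E(w)$. Outside $E(w_\tau)$ we have $M_1(Z_\alpha w_\tau)\ge0$. Lemma 3(ii) now gives, for $\tau\neq1$,
$$\int_{E(w)}M_1(Z_\alpha w_\tau)\ge-\int_{E(w_\tau)}\det Z_\alpha w_\tau\ge-(1-\tau)_+^2,\qquad \int_{E(w)}\det Z_\alpha w=1.$$
Integrating in $\tau$ and summing over $i$ yields $\int_{E(w)}\Phi(Z_\alpha w)\ge\Phi(I)>0$. The function $\Phi^+1_{\{\operatorname{ind}\le1\}}$ is upper semicontinuous, so letting $\alpha\to0$ gives
$$\int_{\{\operatorname{ind}Zw\le1\}}\Phi^+(Zw)\ge\Phi(I).\tag{7}$$

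**Step 2: the sign of $\Phi$.** By (7), it suffices to show that
$$Z=\operatorname{diag}(v,X),\quad\operatorname{ind}Z\le1,\quad\Phi(Z)>0\quad\Longrightarrow\quad cv+\mathcal M^-(X)\ge0.$$
By continuity we may assume that $Z$ is nonsingular. The case $Z>0$ is trivial, so let $\det Z<0$.

With $\mu_i=(X^{-1})_{ii}$,
$$\det(Z-\tau T_i)=(1-\tau/v)(1-\tau\mu_i)\det Z,$$
and $\tau_0$ is the first positive root. Integration gives
$$\Phi(Z)=\frac{\det Z}{r\delta(1-\delta)}\sum_i\psi(1/v,\mu_i),$$
where
$$\psi(a,b)=\max(a,b)^{\delta-1}\big(r\max(a,b)+\delta\min(a,b)\big).$$
Thus $\sum_i\psi(1/v,\mu_i)<0$.

*Suppose $v<0$ and $X>0$.* Chebyshev's sum inequality and the bound $\mu_iX_{ii}\ge1$ give
$$\frac{r|v|}\delta<\frac{\sum\mu_i^{\delta-1}}{\sum\mu_i^\delta}\le\frac1n\sum\mu_i^{-1}\le\frac{\operatorname{tr}X}n.$$
This says that $cv+\operatorname{tr}X>0$.

*Suppose $v>0$.* Scale so that $v=1$. The eigenvalues of $X$ are $x_1,\dots,x_{n-1}>0$ and $-y<0$.

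The function $\psi(1,\mu)$ is $C^1$ in $\mu$. It is affine for $\mu\le1$, and its second derivative for $\mu>1$ is $-r\delta(1-\delta)\mu^{\delta-3}(\mu-1)$. So it is concave. The diagonal of $X^{-1}$ is majorized by its spectrum, and hence
$$0>\sum_i\psi(1,\mu_i)\ge r-\frac\delta y+\sum_{j<n}\psi(1,1/x_j).$$

Next, $\psi(1,1/x)\ge4/(r+\delta x)$ for all $x>0$. For $x\ge1$ this reads $(r+\delta/x)(r+\delta x)\ge4$, which is Cauchy–Schwarz. For $x\le1$ it reads $(r+\delta x)/2\ge x^{\delta/2}$, which is the weighted AM–GM inequality.

By Cauchy–Schwarz and (6),
$$\frac\delta y>r+\sum_{j<n}\frac4{r+\delta x_j}\ge\frac{(r+2(n-1))^2}{nr+\delta\sum x_j}=\frac{\delta K}{c+\sum x_j}.$$
This says that $c+\sum x_j-Ky>0$. ∎

## 4. Proof of Proposition 4 when $p<n$

Let $k=\lfloor p\rfloor$, so $1\le k\le n-1$. Let $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$ be the Gårding cone, for symmetric $N\times N$ matrices or for their spectra. We use these standard facts:

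- The cone is convex and is preserved by adding nonnegative matrices.
- Its elements have at least $k$ positive entries.
- Deleting an entry gives an element of $\Gamma_{k-1}$, and deleting a negative entry gives an element of $\Gamma_k$.

### 4.1. The function $Q$

For $Z\in\overline\Gamma_k$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_N$, put
$$G(Z,s)=\sum_{j=0}^N(-1)^{k-j}\frac{\sigma_j(Z)s^{p-j}}{p-j},\qquad Q(Z)=G(Z,\lambda_k),$$
with $Q=0$ if $\lambda_k=0$. The next lemma is from [CTW, §§3–4]. We recall its proof.

**Lemma 5.** *The function $Q$ is continuous and $p$-homogeneous, and $Q\le0$ on $\partial\Gamma_k$. Moreover*
$$Q(Z)=\int_0^\infty\Big[M_{k-1}(\tau I-Z)+\sum_{j\le k}(-1)^{k-j}\sigma_j(Z)\tau^{N-j}\Big]\tau^{-1-\delta}d\tau,\tag{8}$$
*and the absolute value of the integrand has integral at most $C|Z|^p$.*

*Proof.* Since $\lambda_k+\dots+\lambda_N\ge0$, these eigenvalues are $O(\lambda_k)$. So $|\sigma_j|\le C|Z|^{k-1}\lambda_k^{j-k+1}$ for $j\ge k$. This gives continuity. Splitting the integral at $\tau=\lambda_k$ gives (8) and the bound.

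At $\tau=1$ the bracket in (8) is $\sigma_k-D_k$, where
$$D_k=\sum_{j<k}(-1)^{k-1-j}\sigma_j+(-1)^k1_{\{\lambda_k\le1\}}\prod_i(1-\lambda_i).$$
By scaling, it suffices to show that $D_k\ge0$ on $\overline\Gamma_k$.

If $\lambda_1\le1$, apply Taylor's formula to $P(\theta)=\prod(1-\theta\lambda_i)$ on $[0,1]$. We have $(-1)^kP^{(k)}=k!\,P\,\sigma_k\big(\lambda_i/(1-\theta\lambda_i)\big)\ge0$, because $\lambda_i/(1-\theta\lambda_i)\ge\lambda_i$.

If $\lambda_1>1$, delete it to obtain $\lambda'$. Then $D_k(\lambda)=\sigma_{k-1}(\lambda')+(\lambda_1-1)D_{k-1}(\lambda')$, with $D_0=0$, and induction applies. ∎

The identity $\sum_i(-1)^i\binom di/(a-i)=(-1)^dd!/\prod_{i=0}^d(a-i)$ shows that $Q(I)>0$. It also gives
$$G\big((1+a,1+b,1,\dots,1),1\big)=Q(I)\Big[1+\frac pN(a+b)+\frac{p(p-1)}{Nn}ab\Big].\tag{9}$$

### 4.2. An envelope

**Lemma 6.** *If $w$ is smooth of mean $I$, then $\int_{\{Zw\in\overline\Gamma_k\}}Q^+(Zw)\ge Q(I)$.*

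*Proof.* Let $\mathcal F$ be the set of continuous $u\le w$ of mean $I$ with $Zu\in\overline\Gamma_k$ in the sense of distributions. It contains $w_I-C$. It is convex and closed under uniform limits. It is closed under maxima, as one sees by taking regularized maxima of mollifications. Let $\underline w=\sup\mathcal F$.

For $a\in\mathbb R^N$ put $S_au=w_I+(u-w_I)(\cdot+a)$. If $u\in\mathcal F$, then
$$S_au-C|a|\in\mathcal F,\qquad\tfrac12(S_au+S_{-a}u)-C|a|^2\in\mathcal F,$$
with $C$ depending only on $w$. The first inclusion shows that $\underline w-w_I$ is Lipschitz, and Dini's theorem then gives $\underline w\in\mathcal F$. The second shows that $\underline w$ is semiconcave. Since $\underline w_t+\Delta\underline w\ge0$, the matrix $Z\underline w$ is bounded.

Almost everywhere on $\{\underline w=w\}$ we have $Z\underline w=Zw$. Almost everywhere else we have $Z\underline w\in\partial\Gamma_k$. To see this, suppose that $Z\underline w(z_0)\in\Gamma_k$ at a noncontact point of twice differentiability. Put $\rho=|x-x_0|^2+|t-t_0|$, and write $\underline w=P+o(\rho)$ with $P$ a polynomial and $ZP=Z\underline w(z_0)$. Choose $\eta$ small and then $\rho_0$ small. On $\{\rho<\rho_0\}$ replace $\underline w$ by $\max\{\underline w,P+\eta(\rho_0/2-\rho)\}$, and repeat this periodically. The result is a larger member of $\mathcal F$, a contradiction.

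Apply Lemma 3(i) to $\tau w_I-\underline w$. The case $\ell=N$ gives $\int\sigma_j(Z\underline w)=\sigma_j(I)$ for all $j$. The case $\ell=k-1$ and (8) then give $\int Q(Z\underline w)\ge Q(I)$. Since $Q\le0$ on $\partial\Gamma_k$, the lemma follows. ∎

### 4.3. The sign of $Q$

Put $\gamma=n$ if $K>(n-1)^2$, and $\gamma=nK/p^2$ if $K<(n-1)^2$. Put $c=\gamma p/\delta$. Substitution shows that in both cases
$$c>1,\qquad\gamma\le n,\qquad 2\sqrt{\gamma nK}-\gamma p+(p-1)(K+n-1)-nK=0.\tag{10}$$
For $Z=(v,x_1,\dots,x_n)$ let $H(Z)=cv+m(\operatorname{diag}x)$. By Lemma 6, Proposition 4 follows from the next statement.

**Lemma 7.** *If $Z\in\overline\Gamma_k$ and $Q(Z)>0$, then $H(Z)>0$.*

*Proof.* Suppose not. The set
$$\{Z\in\overline\Gamma_k:\ \sigma_1=1,\ Q\ge0,\ H\le0\}$$
is compact. For $k\ge2$ this follows from $|Z|\le\sigma_1$. For $k=1$ it follows because (8) and AM–GM give $Q<0$ on $\{\sigma_1=0\}\setminus\{0\}$.

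On this set, first maximize $Q$, then minimize $H$ among the maximizers, then minimize $|Z|$. The resulting $Z$ has $Q(Z)>0$. So $Z\in\Gamma_k$ and $b=\lambda_k(Z)>0$.

Write $m(\operatorname{diag}x)=\sum a_ix_i$ with weights $a_i\in\{1,K\}$, where $a_i=K$ only if $x_i<0$. For $\mathcal T_K$, at most one weight is $K$. If $a_i=1$, then $v\le x_i$; otherwise exchanging $v$ and $x_i$ would lower $H$, because $c>1$.

*Entries $x_i$ with equal weights are equal.* Suppose $a_1=a_2$ and $x_1\ne x_2$. Let $Z_\theta$ have the entries $x_1+\theta$ and $x_2-\theta$ in their place. Then $H(Z_\theta)\le H(Z)$.

At most one of $x_1,x_2$ equals $b$. So $\lambda_{k+1}(Z_\theta)\le b\le\lambda_{k-1}(Z_\theta)$ for small $\theta$, where $\lambda_0=\infty$. The formula
$$\partial_sG=(-1)^ks^{-1-\delta}\prod_i(s-\lambda_i)$$
shows that $s=\lambda_k$ maximizes $G$ on the positive part of $[\lambda_{k+1},\lambda_{k-1}]$. Since $G(\cdot,b)$ is symmetric and multi-affine, there is a constant $C'$ with
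$$Q(Z_\theta)\ge G(Z_\theta,b)=Q(Z)+C'\big[(x_1+\theta)(x_2-\theta)-x_1x_2\big].$$
The bracket changes sign at $\theta=0$, so maximality forces $C'=0$. Moving the two entries towards each other then contradicts the minimality of $|Z|$.

Thus $Z$ consists of $v$, of $n-j$ entries $x\ge v$ of weight $1$, and of $j$ entries $-y<0$ of weight $K$. For $\mathcal T_K$ we have $j\le1$. For $\mathcal A_K$ we have $k=n-1$, so $j\le2$. In each case we show that $H(Z)>0$, a contradiction.

*Case $j\le1$.* Here $b=x$, and we scale so that $x=1$. Write $Z=(v,1,\dots,1,1-\beta)$ with $\beta\ge0$, and put $d=n-(p-1)\beta$. By (9),
$$\gamma(n-p\beta)+cvd>0.\tag{11}$$
If $j=0$, then $\beta=0$ and $H=cv+n>n-\gamma\ge0$.

Let $j=1$. If $d\le0$, then (11) forces $v<0$. Deleting $v$ gives an element of $\Gamma_k$, whence $k\beta<n$ and $d>0$. So $d>0$ in any case. Now $(p-1)(n-p\beta)=pd-n$, and (11) gives
$$(p-1)H>\frac{\gamma n}d+Kd-\gamma p+(p-1)(K+n-1)-nK.$$
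The right side is nonnegative by AM–GM and (10).

*Case $j=2$.* Now $1<\delta<2$, $c=np/\delta$ and $b=v$. Scale so that $v=1$. Put $\omega=1+(n-2)/x$, with $\omega=1$ if $n=2$. Deleting one negative entry gives an element of $\Gamma_{n-1}$, so $y\omega<1$. Let
$$P(s)=(s+y)^2(1-s)_+(1-s/x)^{n-2}.$$
Termwise integration shows that $Q(Z)$ is a positive multiple of
$$J=\int_0^\infty\big[P(s)-P(0)-P'(0)s\big]s^{-1-\delta}\,ds.$$

If $n=2$, then
$$(\delta-1)(2-\delta)J=\frac{2-\delta}\delta y^2-2y+\frac{\delta-1}{3-\delta}.$$
This decreases on $[0,1]$ and is negative at $y=(\delta-1)/2$. So $2y<\delta-1$. On $[1,2]$ we have $(4-\delta)^2(\delta-1)\le4\le2\delta(3-\delta)$. By (6), $2Ky<c$, which says that $H>0$.

If $n\ge3$, use $P(s)\le(s+y)^2e^{-\omega s}$. Both sides have the same value and derivative at $0$. Hence, with Euler's $\Gamma(-\delta)>0$,
$$0<J\le\omega^{\delta-2}\,\Gamma(-\delta)\big[(y\omega-\delta)^2-\delta\big].$$
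Since $y\omega<1$, we get $y\omega<\delta-\sqrt\delta\le\frac4{27}\delta^2$. Also $c\ge n(n-1)/2\ge n^2/3$. By (6) and Cauchy–Schwarz,
$$2Ky\omega<\tfrac8{27}(2n-1)^2\le\big(\tfrac n{\sqrt3}+n-2\big)^2\le(\sqrt c+n-2)^2\le\big(c+(n-2)x\big)\omega.$$
For the second inequality, take square roots, check $n=3$, and compare slopes. Again $H>0$. ∎

This completes the proof of Proposition 4.

## 5. The estimates in Theorem 1

Let $p>p_*(n,K)$ and $q=p/(p-1)$.

**A periodic estimate.** Choose $K'>K$ so that $p_*(n,K')<p$ is not an integer. Choose $\theta>1$ so that $\theta\mathcal A$ lies in the interior of the corresponding class with constant $K'$. Apply Proposition 4 to that class.

On its set of integration, $cw_t+\theta A:D^2w\ge\eta|D^2w|$ for all $A\in\mathcal A$, with a fixed $\eta>0$. Hence $|Zw|\le C(cw_t+\theta A:D^2w)$ there. Rescale time so that $L=(c/\theta)\partial_t+A:D^2$; by a covering argument, this does not affect (2). Hölder's inequality gives
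$$\|(Lw)^+\|_{L^p(\mathbb T)}\ge c_1>0\quad\text{for every smooth $w$ of mean }I.\tag{12}$$

**Proof of (2).** Replace $W$ and $A$ by
$$W_\eta=W*\varrho_\eta+\eta,\qquad A_\eta=\big((AW)*\varrho_\eta+\eta I\big)/W_\eta,$$
where $\varrho_\eta$ is a mollifier. Since $\mathcal A$ is convex, this reduces the problem to smooth data. By scaling and covering, it suffices to prove that, for $\rho=1/10$,
$$\int fW\le C\|f\|_p\int_{C_{4\rho}}W\qquad\text{for }0\le f\in C_c^\infty(C_\rho),\ f\not\equiv0.\tag{13}$$

Extend $f$ and $A|_{C_{4\rho}}$ smoothly and periodically, keeping $A$ in $\mathcal A$. By the Fredholm alternative and the strong maximum principle, there is a positive periodic adjoint solution $W_0$, and $Lu=g$ is solvable on $\mathbb T$ whenever $\int gW_0=0$. Since $n\le Lw_I\le C$, there are $\lambda>0$ and a periodic $u$ with
$$Lu=\lambda Lw_I-f,\qquad\min u=0.$$
Applying (12) to $w_I-u/\lambda$ gives $\lambda\le C\|f\|_p$.

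We have $Lu\le C\lambda$ everywhere, and $Lu\ge0$ off the support of $f$. The Krylov–Safonov weak Harnack inequality and periodicity give $\|u\|_{L^{s}(\mathbb T)}\le C\lambda$ for some $s>0$. The local maximum principle then gives
$$0\le u\le M:=C\|f\|_p\quad\text{on }C_{4\rho}\setminus C_{3\rho/2}.$$
Both results are in [Li, Ch. VII].

Take $\zeta\in C_c^\infty(C_{3\rho})$ equal to $1$ on $C_{2\rho}$, and put $g=M(3\zeta-1)$. Let $\mu(a,b)$ be a smooth concave regularization of $\min(a,b)$, equal to it when $|a-b|\ge M$, with $\mu_a,\mu_b\ge0$ and $\mu_a+\mu_b=1$. Define
$$\varphi=u+M\ \text{ in }C_{2\rho},\qquad\varphi=\mu(u,g)+M\ \text{ in }C_{4\rho}\setminus C_{3\rho/2}.$$
The definitions agree on the overlap, and $\varphi$ vanishes outside $C_{3\rho}$. By concavity, $L\varphi\le-f+CM$. Now $\int WL\varphi=0$ gives (13).

**Proof of (1).** Assume also that $p>(n+2)/2$. For smooth $A$, let $\mathcal G(z_0,\cdot)$ be the fundamental solution, extended by zero for $t<t_0$. It is an adjoint solution away from $z_0$, and its mass on $z_0+C_{4r}$ is $O(r^2)$. The scaled form of (2) gives
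$$\|\mathcal G(z_0,\cdot)\|_{L^q(z_0+(C_{2r}\setminus C_r))}\le Cr^{2-(n+2)/p}.$$
Summing over dyadic $r$ bounds $\|\mathcal G(z_0,\cdot)\|_{L^q(U)}$ uniformly for $z_0\in U$. Comparison of $u$ with the potential of $(Lu)^-1_U$ proves (1) for smooth $A$ and $u$.

In general, mollify both on interior subcylinders. The function $u$ converges uniformly and $Lu$ converges in $L^p$. Then exhaust $U$.

Finally, let $n\le4$ and $K<(n-1)^2$. Then $\mathcal A_K\subset\mathcal A_{(n-1)^2}$, and the latter class has $p_*=n-1\le(n+2)/2$. So (1) holds for $\mathcal A_K$ whenever $p>(n+2)/2$. ∎

## 6. Sharpness in Theorem 1

A *splitting* replaces a diagonal matrix by two matrices that differ from it in one entry, with probabilities that preserve the mean. Finitely many splittings, starting from $\Lambda$, produce atoms $Z_a$ with probabilities $\nu_a$.

**Lemma 8.** *Let $\Omega$ be bounded and open, and let $\eta'>0$. There is $\phi\in C_c^\infty(\Omega)$ with $|\phi|\le\eta'$ such that:*

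- *$\Lambda+Z\phi$ stays within $\eta'$ of the union of the splitting segments;*
- *$\Lambda+Z\phi=Z_a$ on disjoint open sets of measure at least $(1-\eta')\nu_a|\Omega|$.*

*The same holds without the time variable.*

*Proof.* For one splitting take $\phi=\chi\lambda^{-2}g(\lambda x_i)$ or $\phi=\chi\lambda^{-1}g(\lambda t)$. Here $\chi$ is a cutoff equal to $1$ on most of $\Omega$, and $g$ is smooth and periodic. Choose $g''$, respectively $g'$, to lie between the two increments and to equal them in almost the prescribed proportions. The error terms are $O(1/\lambda)$, and they vanish where $\chi\equiv1$. Iterate on the open sets where the matrix is constant. ∎

The heat kernel is not in $L^{(n+2)/n}$ near its pole, so (1) requires $p>(n+2)/2$. By Hölder's inequality, it remains to disprove (1) and (2) for $\mathcal T_K$ at $p=p_*$ and $q=p/(p-1)$. Put
$$y=\max\{K^{-1/2},(n-1)/K\},\qquad v_0=Ky-n+1\ge0.$$
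Then
$$p=\frac n{1+y}+\frac{v_0}{v_0+n}.\tag{14}$$

Fix a small $\eta>0$, put $h=\eta^2$, and start from $\Lambda=\operatorname{diag}(v_0,1,\dots,1)$. A round starting from $s\Lambda$ performs these splittings in succession:

- each spatial entry $s$ splits into $(1+h)s$ and $-(y-\eta)s$;
- if $v_0>0$, the time entry splits into $(1+h)v_0s$ and $-ns$.

A branch stops as soon as it takes a negative value. Every stopped atom $(v,X)$ of this round satisfies $v+m(X)\le C\eta s$. The surviving atom is $(1+h)s\Lambda$, and its conditional probability is
$$\pi=\Big(\frac{1+y-\eta}{1+y-\eta+h}\Big)^n\frac{v_0+n}{v_0+n+hv_0}.$$
By (14), $\vartheta:=\pi(1+h)^p\le1-c_2\eta h$ for a fixed $c_2>0$. After $R$ rounds, the mean of $((v+m(X))^+)^p$ is therefore at most
$$Ch\eta^p\sum_{i\ge0}\vartheta^i+C\vartheta^R\le C\eta^{p-1}+C\vartheta^R.$$
This can be made arbitrarily small.

Apply Lemma 8, and put $w=w_\Lambda+\phi$. Choose $A\in\mathcal T_K$ measurably so as to minimize $A:D^2w$, and then mollify $A$. We obtain smooth coefficients for which both $\|\phi\|_\infty$ and $\|(Lw)^+\|_{L^p(\Omega)}$ are arbitrarily small.

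For (1), take $\Omega=U$. Fix a nonzero $\chi\ge0$ in $C_c^\infty(U)$ with $|L\chi|\le1$ for all admissible $L$. Since $Lw_\Lambda\ge n$, the function $u=\chi-\phi$ satisfies $Lu\ge-Lw$. It vanishes on $\partial U$, and $\sup u$ stays bounded away from zero. So (1) fails.

For (2), let $\Omega$ be a period cell and make the construction periodic. The periodic adjoint solution with $\int W_0=1$ satisfies
$$n\le\int W_0Lw_\Lambda=\int W_0Lw\le\|W_0\|_q\,\|(Lw)^+\|_p.$$
So $\|W_0\|_q$ is unbounded, and (2) fails. Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

Let $P_j(\tau)=(1-\tau)_+^{n-j}(1+y_j\tau)^j$. This function is log-concave, with $P_j(0)=1$ and $P_j'(0)>0$. So $1-P_j$ changes sign exactly once, from negative to positive, at some $\tau_j>0$.

The integral in (4), multiplied by $\tau_j^\varepsilon$, therefore decreases strictly from $+\infty$ to $-\infty$ as $\varepsilon$ runs over $(0,1)$. Thus $\varepsilon_j$ is well defined. The single sign change also gives
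$$\int_{\tau_0}^\infty(1-P_j(\tau))\,\tau^{-1-\varepsilon_*}d\tau\ge0\qquad\text{for all }\tau_0\ge0\text{ and all }j.\tag{15}$$

### The estimate at $\varepsilon=\varepsilon_*$

Take a cutoff $\zeta\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Extend $\tilde u=\min(u+2-4\zeta,0)$ by zero to $[-2,2]^n$, and then periodically. It satisfies $\mathcal M^-(D^2\tilde u)\le na$ for some $a=a(n,K)>0$. On $B_{1/2}$ we have $\Theta_u\le\Theta_{\tilde u}+128$, where $\Theta_{\tilde u}$ is defined using paraboloids on all of $\mathbb R^n$.

Let $v$ be an inf-convolution of $\tilde u$. It is periodic and semiconcave, and $X=D^2v-aI$ satisfies $\mathcal M^-(X)\le0$ almost everywhere. Put $E_s=\{\Theta_v\le s\}$.

Sliding paraboloids from below shows that $x\mapsto x+Dv(x)/s$ maps $E_s$ onto the torus. This map is Lipschitz on $E_s$, by semiconcavity. Writing $\langle\cdot\rangle$ for the average over a period, the area formula gives
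$$\big\langle1_{E_s}\det(I+D^2v/s)\big\rangle\ge1.$$

For $\tau=1/(s+a)$ define $\Pi_x(\tau)=1_{E_s}(x)\det(I+\tau X(x))$, and put $\Pi_x(\tau)=0$ for $\tau\ge1/a$. Since $I+\tau X=(1-a\tau)(I+D^2v/s)$,
$$\langle\Pi_x(\tau)\rangle\ge(1-a\tau)_+^n\qquad\text{for all }\tau>0.\tag{16}$$

On $E_s$ we have $I+\tau X\ge0$. If $X(x)\le0$, then $\Pi_x\le1$. Otherwise $X(x)$ has $j$ positive eigenvalues, with $1\le j\le n-1$. Let $-b<0$ be the mean of the remaining eigenvalues. The mean of the positive ones is at most $y_jb$. Applying AM–GM in each group gives $\Pi_x(\tau)\le P_j(b\tau)$.

By (15), in both cases
$$\int_{\tau_0}^\infty(1-\Pi_x(\tau))\,\tau^{-1-\varepsilon}d\tau\ge0.$$
If $\tau_0=1/(s+a)$ and $x\notin E_s$, this integral equals $(s+a)^\varepsilon/\varepsilon$. Averaging and using (16),
$$\frac{(s+a)^\varepsilon}\varepsilon\,\langle1_{E_s^c}\rangle\le\int_0^\infty\big(1-(1-a\tau)_+^n\big)\tau^{-1-\varepsilon}d\tau=C(n,K).$$

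Now let the inf-convolutions converge uniformly to $\tilde u$. A point that lies in infinitely many of the corresponding sets $E_s$ satisfies $\Theta_{\tilde u}\le s$. Fatou's lemma gives (3).

### Failure for $\varepsilon>\varepsilon_j$

Fix $j$ and a small $h>0$, and put $y=y_j/(1+h)^2$. Start from $-I$. At the start of a round with scale $s$, each surviving diagonal matrix has entries in $\{-s,ys\}$, and fewer than $j$ of them are positive. Split each entry in succession into $-(1+h)s$ and $(1+h)ys$. Stop a branch as soon as $j$ entries are positive.

On every splitting segment,
$$\mathcal M^-\le s\big[j(1+h)y-K(n-j)\big]<0.\tag{17}$$

A negative entry changes sign with probability $h/(1+y_j)+O(h^2)$. A positive entry changes sign with probability $hy_j/(1+y_j)+O(h^2)$. Let $f$ be a function of the number $i$ of positive entries. Its expectation after one round is $f+h\mathcal Jf+O(h^2)$, where
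$$\mathcal Jf(i)=\frac{(n-i)\big(f(i+1)-f(i)\big)+iy_j\big(f(i-1)-f(i)\big)}{1+y_j}.$$

For $0\le i\le j$ put $R_i(\tau)=(1-\tau)_+^{n-i}(1+y_j\tau)^i$, and choose
$$f(i)=\int_0^\infty(1-R_i(\tau))\,\tau^{-1-\varepsilon_j}d\tau.$$
Then $f$ is strictly decreasing and $f(j)=0$, so $f(i)>0$ for $i<j$. Direct computation gives $\mathcal JR_i=-\tau R_i'$ for $i<j$. Integration by parts then gives $\mathcal Jf=-\varepsilon_jf$.

Hence the probability of surviving $R$ rounds is at least $c_3(1-\varepsilon_jh-Ch^2)^R$. Given $\varepsilon'\in(\varepsilon_j,\varepsilon)$, choose $h$ so small that this is at least $c_3s^{-\varepsilon'}$, where $s=(1+h)^R$.

Apply Lemma 8 in $B_{1/2}$. By (17), for small $\eta'$ we obtain a smooth function $u=-|x|^2/2+\phi$ with $|u|\le1$ and $\mathcal M^-(D^2u)\le0$. Its Hessian has the eigenvalue $-s$ on a set of measure at least $c_4s^{-\varepsilon'}$, and $\Theta_u\ge s$ on that set. Letting $R\to\infty$ contradicts (3). ∎
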